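\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ep}{\epsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{result}{Result}[section]
\newtheorem{lem}[result]{Lemma}
\newtheorem{prp}[result]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[result]{Remark}
\newtheorem{defn}{Definition}

\title{Lower bounds for $r_3(N)$ from blocks with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct subsets of $\{1,\dots,N\}$ of size $\gg N2^{-2.51\sqrt{\log_2N}}$ with no arithmetic progression of length $3$. The best previous constant in the exponent, due to Elsholtz and Roth, was about $2.607$. The gain comes from building blocks which are allowed to contain cosets of finite $2$-groups.
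\end{abstract}

\maketitle

\section{Introduction}

A subset of an abelian group is \textit{$3$-AP-free} if the equation $x+z=2y$ has no solutions in it other than those with $x=y=z$. We write $r_3(N)$ for the size of the largest such subset of $\{1,\dots,N\}$.

Since 1946, the strongest lower bounds have all had the shape\footnote{Our notation is collected in Section~\ref{prelim}.}
\begin{equation}\label{shape}
    r_3(N)\ge N2^{-(C+o(1))\sqrt{\log_2N}}.
\end{equation}
Behrend \cite{behrend} obtained $C=2\sqrt2\approx2.828$, and Elkin \cite{elkin} (see also \cite{greenwolf}) sharpened the $o(1)$ term. Building on a finite field construction of Elsholtz, Proske, and Sauermann \cite{EPS}, Hunter \cite{hunter} lowered the constant to $2\sqrt{\log_2(32/9)}\approx2.706$, and the four authors together \cite{EHPS} reached $2\sqrt{\log_2(24/7)}\approx2.667$. The current record is $C\approx2.607$, proved very recently by Elsholtz and Roth \cite{ER}. For upper bounds, see \cite{KM,raghavan}.

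Here we bring the constant in \eqref{shape} below $2.51$.

\begin{thm}\label{main}
    The bound \eqref{shape} holds with
    \[C=2\sqrt{2\log_2(1/c)}<2.51,\qquad\text{where }c:=0.5794.\]
    In particular, $r_3(N)\gg N2^{-2.51\sqrt{\log_2N}}$ for $N\ge1$.
\end{thm}

\begin{rmk}
    The same construction gives $3$-AP-free subsets of $\F_p^n$ of size at least $(0.5794\,p)^n$, for any odd prime $p$ and all large $n$ (Theorem~\ref{fields}). The corresponding constant in \cite{ER} is $0.554993$. Our proofs are self-contained, and the one numerical step (Lemma~\ref{test}) can be checked by hand.
\end{rmk}

\subsection{Additional discussion}

As usual for constructions of Behrend type, Theorem~\ref{main} is the best member of a family of bounds indexed by a dimension $D$. Throughout the paper, $c=0.5794$.

\begin{prp}\label{param}
    There is an integer $d\ge1$ such that, for all $N\ge1$ and all positive multiples $D$ of $d$,
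    \[r_3(N)\gg\frac1D\,N\,c^D\,N^{-2/D}.\]
\end{prp}

\noindent The number $c$ is the density which survives per dimension. For comparison, it is $1/2$ in \cite{behrend}, about $0.530$ in \cite{hunter}, about $0.540$ in \cite{EHPS}, and about $0.555$ in \cite{ER}.

To deduce Theorem~\ref{main}, let $N\ge2$, put $\kappa:=\log_2(1/c)$, and let $D$ be the least multiple of $d$ with $D\ge\sqrt{2\log_2(N)/\kappa}$. Then
\[\kappa D+\frac{2\log_2N}{D}\le2\sqrt{2\kappa\log_2N}+\kappa d,\]
so Proposition~\ref{param} gives
\[r_3(N)\gg(\log N)^{-1/2}N2^{-2\sqrt{2\kappa\log_2N}}.\]
Finally $\kappa<0.7874$, whence $C^2=8\kappa<6.3<2.51^2$.

\subsection{Outline of ideas}

We first recall how the earlier improvements work. One finds a ``building block'' $S$ in a torus $\T^d$ of fixed dimension, together with a weight on $S$ which is strictly convex along progressions. In a high power of $S$, a thin level set of the total weight takes the place of Behrend's sphere. This level set is pulled back to the integers by a random affine map, following Green and Wolf \cite{greenwolf}. The resulting density per dimension is $\mu(S)^{1/d}$.

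The blocks of \cite{EPS,hunter,EHPS} have $d=2$. Elsholtz and Roth \cite{ER} introduced a tower of blocks, adding one coordinate at a time. The new coordinate ranges over $3/4$ of the circle rather than $1/2$, so progressions can wrap around in it. Wrapping in one direction does no harm. They exclude the other direction by trimming the previous block along a moving cut, in such a way that the exclusion is inherited from one floor to the next. The volumes are then governed by a positive linear operator. We take all of these features from \cite{ER}, and add two ideas.

\begin{itemize}
    \item \textit{Bounded torsion is free.} We only ask the weight to detect $q\alpha$, where $\alpha$ is the common difference and $q$ is a fixed power of $2$. This costs nothing, since multiplying a uniformly random point of a torus by $q$ leaves it uniformly random. The benefit is that the full preimage of a block under $x\mapsto-2x$ is now another block, of the same measure.
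    \item \textit{The induction should be about zero sums.} As in the study of tri-colored sum-free sets (see \cite{KSS}), we read $x+z=2y$ as $x+z+(-2y)=0$. Over half of the circle we place a set $L$ in which no three points sum to zero. Over the extra quarter we then take every $y$ with $-2y\in L$. A progression wrapping in the harmful direction would produce a zero sum in $L$, so there is none.
\end{itemize}

\noindent In \cite{ER}, a slice over the extra quarter has its next coordinate confined to two arcs of length at most $1/4$. For us such a slice can be the preimage of the entire previous floor, and the two arcs can have length $3/8$. This is the source of the improvement. Our sets do not satisfy the hypotheses placed on blocks in \cite{EHPS,ER} (see Remark~\ref{cosets}), so the first bullet is needed to make use of the second.

\section{Preliminaries}\label{prelim}

\subsection{General notation}

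We write $X\gg Y$ when $X/Y$ is bounded below by a positive absolute constant, and $o(1)$ for a quantity tending to zero as $N\to\infty$. We put $[N]:=\{1,\dots,N\}$.

By a \textit{$3$-AP} we mean an ordered triple $(x,y,z)$ with $x+z=2y$. Its entries need not be distinct. When a $3$-AP has been fixed and $f$ is a real function defined at its entries, we abbreviate
\[\Delta f:=f(x)+f(z)-2f(y).\]

\subsection{Torus notation}

Let $\T^d:=(\R/\Z)^d$, with Haar probability measure $\mu$. All sets and functions that we construct are Borel. For $t\in\T$, let $\|t\|$ be the distance from $t$ to the nearest integer, and for $x\in\T^d$ let $\|x\|^2:=\sum_i\|x_i\|^2$. For a non-zero integer $q$ we have $\|qx\|\le|q|\,\|x\|$, and
\begin{equation}\label{haar}
    \mu(\{x:qx\in X\})=\mu(X)\qquad\text{for all Borel }X\subset\T^d.
\end{equation}

\subsection{Extra notation}

The \textit{height} $h(x)$ of $x\in\T^d$ is the representative of $x_1$ in $[-1/6,5/6)$. We will often use that
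\begin{equation}\label{fold}
    \text{if }\ \tfrac13<h(x)<\tfrac7{12},\quad\text{then }\ h(-2x)=1-2h(x)\in\left(-\tfrac16,\tfrac13\right).
\end{equation}
For $d\ge2$, the \textit{tail} of $x$ is $x':=(x_2,\dots,x_d)\in\T^{d-1}$. The \textit{slice} of $X\subset\T^d$ at height $a$ is the set $\{x':x\in X,\ h(x)=a\}$.

\section{Main Construction}

\subsection{Setup}

The following building block will be constructed in Section~\ref{obtaining}.

\begin{prp}\label{block}
    There exist an integer $d\ge1$, a power of two $q$, a real number $M\ge1$, a set $S\subset\T^d$ with $\mu(S)>c^d$, and a function $f:S\to[0,M]$, such that every $3$-AP $(x,y,z)$ in $S$ satisfies
    \[f(x)+f(z)-2f(y)\ge\|q(y-x)\|^2.\]
\end{prp}

\noindent This should be compared with \cite[Proposition~2.2]{EHPS}, where the right-hand side is positive whenever $x\ne z$. We fix $d,q,M,S,f$ for the rest of this section, and regard $d,q,M$ as absolute constants.

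\subsection{Passing to the integers}

Apart from the factor $q$, this step is the argument of \cite{greenwolf,hunter,EHPS}. We begin with the substitute for Behrend's sphere.

\begin{prp}\label{shell}
    Let $D=dD_0$ for an integer $D_0\ge1$, and let $0<\delta\le1$. There is a set $\cA\subset\T^D$ with
    \[\mu(\cA)\ge\frac{\delta^2}{3MD_0}\,\mu(S)^{D_0}\]
    such that every $3$-AP $(x,y,z)$ in $\cA$ has $\|q(y-x)\|<\delta$.
\end{prp}

\begin{proof}
    Define $F:S^{D_0}\to[0,MD_0]$ by $F(x^{(1)},\dots,x^{(D_0)}):=\sum_if(x^{(i)})$. Summing Proposition~\ref{block} over the factors shows that $\Delta F\ge\|q(y-x)\|^2$ for every $3$-AP in $S^{D_0}$.

    We can cover $[0,MD_0]$ by at most $2MD_0/\delta^2+1\le3MD_0/\delta^2$ half-open intervals of length $\delta^2/2$. Among their preimages under $F$, let $\cA$ be one of largest measure. Then $\cA$ is as large as claimed, and every $3$-AP in $\cA$ has $\Delta F<\delta^2$.
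\end{proof}

\begin{proof}[Proof of Proposition~\ref{param}]
    Write $D=dD_0$, put $\delta:=N^{-1/D}/4$, and take $\cA$ from Proposition~\ref{shell}.

    Choose $\theta\in\T^D$ uniformly at random. For each $t\in[N]$, the point $qt\theta$ is uniform by \eqref{haar}, so the event $\|qt\theta\|<\delta$ has probability at most $(2\delta)^D=2^{-D}/N$. By a union bound, we may fix $\theta$ with
    \begin{equation}\label{separated}
        \|qt\theta\|\ge\delta\qquad\text{for all }t\in[N].
    \end{equation}

    For $\xi\in\T^D$, let $A_\xi:=\{n\in[N]:\xi+n\theta\in\cA\}$. If $A_\xi$ contained $n,n+t,n+2t$ with $t\ge1$, then $\cA$ would contain a $3$-AP with $y-x=t\theta$. Proposition~\ref{shell} would then give $\|qt\theta\|<\delta$, contrary to \eqref{separated}. So each $A_\xi$ is $3$-AP-free. The average of $|A_\xi|$ over $\xi$ is $N\mu(\cA)$, and therefore
    \[r_3(N)\ge N\mu(\cA)\ge\frac{1}{48MD}\,N\,c^D\,N^{-2/D}.\qedhere\]
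\end{proof}

\section{Obtaining the building block}\label{obtaining}

In this section $d$ is a variable. Our block will be a slight truncation of the following set $T_d$, for a large value of $d$.

\begin{defn}\label{tower}
    Let $T_1:=\{x\in\T:0<h(x)<1/2\}$. For $d\ge2$, let
    \begin{align*}
        L_d&:=\left\{x\in\T^d:\ -\tfrac16<h(x)<\tfrac13,\quad x'\in T_{d-1},\quad h(x')<\tfrac13+\tfrac54h(x)\right\},\\
        U_d&:=\left\{x\in\T^d:\ \tfrac13<h(x)<\tfrac7{12},\quad -2x\in L_d\right\},
    \end{align*}
    and $T_d:=L_d\cup U_d$.
\end{defn}

\noindent The slope $5/4$ plays no role until we compute volumes. With slope $1$, the set $T_2$ has area $7/24$, and is essentially the block of \cite{EPS} in the form given to it in \cite{ER}.

\vspace{3mm}

We first prove two lemmas about heights. The first is the property which passes from each floor to the next.

\begin{lem}\label{zero sum}
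    If $x,y,z\in T_d$ satisfy $x+y+z=0$, then $h(x)+h(y)+h(z)=1$.
\end{lem}

\begin{proof}
    The number $s:=h(x)+h(y)+h(z)$ is an integer. If $d=1$, then $0<s<3/2$, so $s=1$.

    Let $d\ge2$, and assume the lemma for $d-1$. All heights in $T_d$ lie in $(-1/6,7/12)$, so $-1/2<s<7/4$, and we only need to rule out $s=0$. In that case $h(x)=-h(y)-h(z)<1/3$, so $x\in L_d$. Likewise $y,z\in L_d$. The tails $x',y',z'$ therefore lie in $T_{d-1}$, sum to zero, and satisfy
    \[h(x')+h(y')+h(z')<1+\tfrac54s=1.\]
    This contradicts the inductive hypothesis.
\end{proof}

\begin{lem}\label{one sided}
    Every $3$-AP $(x,y,z)$ in $T_d$ satisfies $h(x)+h(z)\ge2h(y)$.
\end{lem}

\begin{proof}
    The number $\Delta h$ is an integer. If $d=1$, then $\Delta h>-1$ and we are done. If $d\ge2$, then $\Delta h>-1/3-7/6=-3/2$, so we only need to rule out $\Delta h=-1$.

    In that case $2h(y)=1+h(x)+h(z)>2/3$. Hence $y\in U_d$, and so $-2y\in T_d$. The points $x,z,-2y$ of $T_d$ sum to zero, while by \eqref{fold} their heights sum to
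    \[h(x)+h(z)+1-2h(y)=0.\]
    This contradicts Lemma~\ref{zero sum}.
\end{proof}

Next we construct the weight. For $d\ge2$, define $\tau:T_d\to T_{d-1}$ by
\[\tau(x):=\begin{cases}x'&\text{if }x\in L_d,\\-2x'&\text{if }x\in U_d.\end{cases}\]
As in \cite{hunter,EHPS}, we open a small gap between the two parts of the block, and use a large coefficient to deal with progressions which cross it. Given $\ep>0$, put $T_{1,\ep}:=T_1$, and for $d\ge2$ put
\[T_{d,\ep}:=\left\{x\in T_d:\ |h(x)-\tfrac13|>\ep,\quad\tau(x)\in T_{d-1,\ep}\right\}.\]
For $d\ge2$, no point of $T_d$ has height $1/3$. By induction on $d$, the sets $T_{d,\ep}$ therefore increase to $T_d$ as $\ep$ decreases to $0$. Thus
\begin{equation}\label{limit}
    \lim_{\ep\to0}\mu(T_{d,\ep})=\mu(T_d).
\end{equation}

\begin{prp}\label{weight}
    For all $d\ge1$ and $\ep>0$, there is a bounded function $f_d:T_{d,\ep}\to[0,\infty)$ such that every $3$-AP $(x,y,z)$ in $T_{d,\ep}$ satisfies
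    \[\Delta f_d\ge\|2^d(y-x)\|^2.\]
\end{prp}

\begin{proof}
    Let $w(x):=(1+h(x))^2$. Given a $3$-AP $(x,y,z)$ in $T_d$, write
    \[E:=(h(x)-h(y))^2+(h(z)-h(y))^2.\]
    Expanding the squares and applying Lemma~\ref{one sided}, we get
    \begin{equation}\label{convex}
        \Delta w=E+2(1+h(y))\,\Delta h\ \ge\ E\ \ge\ \|y_1-x_1\|^2.
    \end{equation}
    So we may take $f_1:=4w$.

    Now let $d\ge2$, and suppose that $f_{d-1}$ has been constructed, with values in $[0,B]$. Define
    \[f_d(x):=Kw(x)+4f_{d-1}(\tau(x)),\qquad\text{where }K:=4^d+(8B+d)\ep^{-2}.\]
    Consider a $3$-AP $(x,y,z)$ in $T_{d,\ep}$.

    \textit{Case 1: the three points all lie in $L_d$, or all lie in $U_d$.} Then $(\tau(x),\tau(y),\tau(z))$ is a $3$-AP in $T_{d-1,\ep}$, and $\tau(y)-\tau(x)$ equals $y'-x'$ or $-2(y'-x')$. For either value,
    \[4\Delta(f_{d-1}\circ\tau)\ge4\|2^{d-1}(\tau(y)-\tau(x))\|^2\ge\|2^d(y'-x')\|^2.\]
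    By \eqref{convex}, we also have $K\Delta w\ge4^d\|y_1-x_1\|^2\ge\|2^d(y_1-x_1)\|^2$. The sum of these two inequalities is the required bound.

    \textit{Case 2: both $L_d$ and $U_d$ contain one of the points.} Then at least one of $h(x),h(z)$ is on the opposite side of $1/3$ from $h(y)$, so $E>\ep^2$. By \eqref{convex},
    \[\Delta f_d\ge K\ep^2-8B\ge d\ge\|2^d(y-x)\|^2.\qedhere\]
\end{proof}

We turn to the measure of $T_d$. For $d\ge2$ and $0<t<30$, let $\ell_d(t)$ be the measure of the slice of $L_d$ at height $1/3-t/60$. (The scaling is chosen to simplify the arithmetic below.) By Definition~\ref{tower},
\begin{equation}\label{slice}
    \ell_d(t)=\mu\left(\left\{x\in T_{d-1}:h(x)<\frac13+\frac{20-t}{48}\right\}\right).
\end{equation}
Given a bounded function $g$ on $(0,30)$, write $G(s):=\int_0^{\min(s,30)}g$ for $s\ge0$, and define
\[(\cK g)(t):=\begin{cases}
    G(30)+\frac12G\left(50-\frac52t\right)&\text{if }0\le t\le20,\\[1mm]
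    G(30)-G\left(\frac54t-25\right)&\text{if }20\le t\le30.
\end{cases}\]
Each value of $\cK g$ is the integral of $g$ against a non-negative function. Hence $\cK$ is linear and preserves pointwise inequalities.

\begin{lem}\label{recursion}
    For $d\ge2$, we have $\mu(T_d)=\frac1{40}\int_0^{30}\ell_d$, and $\ell_{d+1}=\frac1{60}\cK\ell_d$ on $(0,30)$.
\end{lem}

\begin{proof}
    Let $0<s<30$. By \eqref{fold}, the slice of $U_d$ at height $1/3+s/120$ is the preimage, under multiplication by $-2$, of the slice of $L_d$ at height $1/3-s/60$. By \eqref{haar}, both slices have measure $\ell_d(s)$. Thus
    \[\mu(L_d)=\frac1{60}\int_0^{30}\ell_d\qquad\text{and}\qquad\mu(U_d)=\frac1{120}\int_0^{30}\ell_d,\]
    which gives the first claim.

    By \eqref{slice}, $\ell_{d+1}(t)$ is the measure of the part of $T_d$ below height $1/3+(20-t)/48$. If $t\le20$, this part consists of $L_d$ together with the slices of $U_d$ for which $s<50-\frac52t$. If $t\ge20$, it consists of the slices of $L_d$ for which $s>\frac54t-25$. Integrating over $s$ gives the second claim.
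\end{proof}

To bound the growth of $\ell_d$ from below, it is now enough to exhibit one approximate eigenfunction of $\cK$.

\begin{lem}\label{test}
    Let $g:[0,30]\to\R$ be the piecewise linear interpolation of the values
    \[\begin{array}{c|cccccccc}
        t&0&8&10&12&14&16&20&30\\\hline
        g(t)&1000&1000&971&930&875&810&666&307
    \end{array}\]
    and let $\Lambda:=34.768$. Then $\cK g\ge\Lambda g$ on $[0,30]$.
\end{lem}

\begin{proof}
    Adding up areas of trapezoids, we find
    \begin{gather*}
        G(10)=9971,\qquad G(15)=14535.75,\qquad G(20)=18314,\\
        G(25)=21195.25,\qquad G(30)=23179.
    \end{gather*}
    Since $g$ is non-negative and non-increasing, $G$ is concave on $[0,\infty)$. Hence $\cK g$ is concave on $[0,20]$. As $g$ is linear between consecutive nodes, the inequality on $[0,20]$ follows from its validity at the nodes, where the values are as follows.
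    \[\begin{array}{c|c|l|l}
        t&50-\frac52t&(\cK g)(t)&\Lambda g(t)\\[1mm]\hline
        0&50&34768.5&34768\\
        8&30&34768.5&34768\\
        10&25&33776.625&33759.728\\
        12&20&32336&32334.24\\
        14&15&30446.875&30422\\
        16&10&28164.5&28162.08\\
        20&0&23179&23155.488
    \end{array}\]

    On $[20,30]$, the bound $G(s)\le1000s$ gives $(\cK g)(t)\ge23179-1250(t-20)$. Both this lower bound and $g$ are linear on $[20,30]$, so it suffices to compare them at the endpoints. The table covers $t=20$, and at $t=30$ we have $10679>10673.776=\Lambda g(30)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{block}]
    Let $g$ and $\Lambda$ be as in Lemma~\ref{test}. By \eqref{slice}, for $0<t<30$ we have
    \[\ell_2(t)=\min\left(\frac12,\ \frac13+\frac{20-t}{48}\right)\ge\frac18\ge\frac{g(t)}{8000}.\]
    Lemmas~\ref{recursion} and~\ref{test} now give $\ell_d\ge(\Lambda/60)^{d-2}g/8000$ for all $d\ge2$, by induction. Consequently
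    \[\mu(T_d)\ge\frac{23179}{320000}\left(\frac{\Lambda}{60}\right)^{d-2}.\]
    Since $\Lambda>34.764=60c$, we may fix $d$ with $\mu(T_d)>c^d$. By \eqref{limit}, we may then fix $\ep>0$ with $\mu(T_{d,\ep})>c^d$. Take $S:=T_{d,\ep}$ and $q:=2^d$, let $f$ be the function $f_d$ from Proposition~\ref{weight}, and let $M\ge1$ be an upper bound for $f$.
\end{proof}

\begin{rmk}\label{cosets}
    The blocks of \cite{EPS,ER} are \textit{reducible}: each non-empty finite subset has a point which is not the midpoint of two distinct points of that subset. For $d\ge3$, the set $T_d$ is not reducible. Indeed, if $h(x)$ is slightly above $1/3$ and $-2x'\in U_{d-1}$, then $x\in U_d$. These conditions are unaffected by adding $1/4$ to $x_3$. So $T_d$ contains a coset of a cyclic group of order $4$, and each point of such a coset is the midpoint of its two neighbours.
\end{rmk}

\section{Conclusion}

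We finish with the finite field version of our bound, and some comments on what remains.

\subsection{In finite fields}

For a finite abelian group $H$ of odd order, let $r_3(H)$ be the size of its largest $3$-AP-free subset. Multiplication by $q$ is injective on $H$, so the torsion in our block is again harmless.

\begin{thm}\label{fields}
    Let $m\ge3$ be odd. For all $n$ which are sufficiently large in terms of $m$,
    \[r_3((\Z/m\Z)^n)\ge(0.5794\,m)^n.\]
    In particular, this applies to $\F_p^n$ for every odd prime $p$.
\end{thm}

\begin{proof}
    Let $d,q,M,S$ be as in Proposition~\ref{block}. Put $D_0:=\lfloor n/d\rfloor$ and $D:=dD_0$, and take $\cA$ from Proposition~\ref{shell} with $\delta:=1/m$. Let $H:=\{x\in\T^D:mx=0\}$, which is isomorphic to a subgroup of $(\Z/m\Z)^n$.

    If $\alpha\in H$ is non-zero, then so is $q\alpha$, because $m$ is odd. Hence $\|q\alpha\|\ge1/m$. It follows that $H\cap(\cA-\xi)$ is $3$-AP-free for every $\xi\in\T^D$. Averaging over $\xi$ gives
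    \[r_3((\Z/m\Z)^n)\ge m^D\mu(\cA)\ge\frac{\left(m^d\mu(S)\right)^{D_0}}{3MD_0m^2}.\]
    The $n$-th root of the right-hand side tends to $m\,\mu(S)^{1/d}$, which is greater than $cm$.
\end{proof}

\noindent The argument gives nothing for even $m$, whereas the bound of \cite{ER} (for progressions with three distinct terms) holds for every modulus.

\subsection{Limits of the construction}

A non-rigorous calculation suggests that $\mu(T_d)^{1/d}$ tends to about $0.5800$, and that $5/4$ is close to the best slope in Definition~\ref{tower}. If so, tuning the present construction would only change $C$ in the third decimal place. It would be interesting to know the supremum of $\mu(S)^{1/d}$ over all blocks which carry a weight as in Proposition~\ref{block}, and whether it is strictly larger than the supremum over reducible sets.

\begin{thebibliography}{99}

\bibitem{behrend} F. A. Behrend, \textit{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946), 331--332.

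\bibitem{elkin} M. Elkin, \textit{An improved construction of progression-free sets}, Israel J. Math. \textbf{184} (2011), 93--128.

\bibitem{EHPS} C. Elsholtz, Z. Hunter, L. Proske, and L. Sauermann, \textit{Improving Behrend's construction: Sets without arithmetic progressions in integers and over finite fields}, arXiv:2406.12290 (2024).

\bibitem{EPS} C. Elsholtz, L. Proske, and L. Sauermann, \textit{New lower bounds for three-term progression free sets in $\F_p^n$}, preprint (2024).

\bibitem{ER} C. Elsholtz and A. Roth, \textit{A tower of reducible sets and new lower bounds for three-term progression-free sets in $\F_p^n$ and in the integers}, arXiv:2611.40206 (2026).

\bibitem{greenwolf} B. Green and J. Wolf, \textit{A note on Elkin's improvement of Behrend's construction}, in Additive Number Theory, Springer, New York, 2010, 141--144.

\bibitem{hunter} Z. Hunter, \textit{New lower bounds for $r_3(N)$}, arXiv:2401.16106 (2024).

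\bibitem{KM} Z. Kelley and R. Meka, \textit{Strong bounds for $3$-progressions}, Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 933--973.

\bibitem{KSS} R. Kleinberg, W. Sawin, and D. Speyer, \textit{The growth rate of tri-colored sum-free sets}, Discrete Analysis (2018), Paper No.~12.

\bibitem{raghavan} R. Raghavan, \textit{Improved bounds for $3$-progressions}, arXiv:2603.27045 (2026).

\end{thebibliography}

\end{document}
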